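\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Car}{\operatorname{Car}}
\newcommand{\wt}[1]{\widetilde{#1}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title[Hankel forms on the Dirichlet space of the polydisc]{Hankel forms and factorization in the Dirichlet space of the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the bounded Hankel forms on the Dirichlet space of the polydisc $\D^n$, for every $n$, by a Carleson measure condition on the symbol, and show that every function in the associated weak product space is a single product. The proof rests on a factorization, with a divisor selected by a fixed point argument.
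\end{abstract}

\maketitle

\section{Introduction}

This paper determines which Hankel forms are bounded on the multi-parameter Dirichlet space. A Hankel form on a Hilbert space $\mathcal H$ of holomorphic functions is a bilinear form
\[
H_b(f,g)=\langle fg,b\rangle_{\mathcal H}.
\]
For the Hardy space of the disc, the theorem of Nehari \cite{Ne} and the $H^1$--BMO duality show that $H_b$ is bounded exactly when $|b'(z)|^2(1-|z|)$ is the density of a Carleson measure. Coifman--Rochberg--Weiss \cite{CRW} extended this to the ball and to commutators of singular integrals. By duality, results of this type amount to \emph{weak factorizations}, that is, to expansions of functions as sums of products.

The Dirichlet space of the disc is considerably harder. Confirming a conjecture of Rochberg, Arcozzi--Rochberg--Sawyer--Wick \cite{ARSW} proved that $H_b$ is bounded if and only if $|b'|^2$ is the density of a Carleson measure for that space; another proof is due to Cascante--Ortega \cite{CO}. The theorem parallels the form boundedness criterion of Maz'ya--Verbitsky \cite{MV} for Schr\"odinger operators. Using the complete Pick property, Jury--Martin \cite{JM} later showed that one product suffices in the corresponding weak factorization.

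In several parameters, the Hardy space statement is the subject of Ferguson--Lacey \cite{FL} and Lacey--Terwilleger \cite{LT}, but a gap has been found in the proof; see \cite{HTV}, and \cite{BP} for a recent result under a Schatten class hypothesis. For the Dirichlet space, Carleson measures were described on the bidisc by Arcozzi--Mozolyako--Perfekt--Sarfatti \cite{AMPS} and on the tridisc by Mozolyako--Psaromiligkos--Volberg--Zorin-Kranich \cite{MPVZ}. A main difficulty in these works is that multi-parameter potentials do not obey the maximum principle. To our knowledge, the bounded Hankel forms on the Dirichlet space of $\D^n$ have not been characterized for any $n\ge2$. We do this for all $n$.

Let $D=\prod_{i=1}^n(1+z_i\partial_{z_i})$. The Dirichlet space $\calD=\calD(\D^n)$ is the Hilbert space of holomorphic functions $f=\sum_\alpha\hat f(\alpha)z^\alpha$ with the inner product
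\[
\langle f,g\rangle_{\calD}=\sum_\alpha(\alpha_1+1)\cdots(\alpha_n+1)\hat f(\alpha)\overline{\hat g(\alpha)}=\int_{\D^n}Df\,\overline{Dg},
\]
where the volume is normalized. The sum makes sense for any two holomorphic functions of which one is a polynomial. For a holomorphic $b$ we can therefore let $\|H_b\|$ be the supremum of $|\langle fg,b\rangle_{\calD}|$ over polynomials $f,g$ in the unit ball of $\calD$. For a function $\mu\ge0$ on $\D^n$ we set
\[
\|\mu\|_{\Car}=\sup\Big\{\int_{\D^n}|f|^2\mu\colon\|f\|_{\calD}\le1\Big\}.
\]
Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $n\ge1$ and let $b$ be holomorphic in $\D^n$. Then, with constants depending only on $n$,
\[
\|H_b\|\sim\big\||Db|^2\big\|_{\Car}^{1/2}.
\]
\end{thm}

For $n\ge2$ even the upper bound needs an argument, since the Leibniz rule produces mixed terms such as $\partial_1f\,\partial_2g$, to which the Carleson condition does not directly apply. The lower bound comes from a factorization, which also yields the next theorem.

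\begin{thm}\label{thm:products}
For a holomorphic $h$ in $\D^n$ the following quantities are comparable, with constants depending only on $n$:
\begin{enumerate}
\item $\|h\|_{\calD\odot\calD}:=\inf\big\{\sum_j\|f_j\|_{\calD}\|g_j\|_{\calD}\colon h=\sum_{j=1}^\infty f_jg_j\big\}$;
\item $\inf\{\|u\|_{\calD}\|v\|_{\calD}\colon h=uv\}$;
\item $\inf\{\|u\|_{\calD}\|v\|_{\calD}\colon Dh=u\,Dv\}$.
\end{enumerate}
In particular, the products of two functions of $\calD$ form a vector space. Under the pairing $\int Dh\,\overline{Db}$, its dual consists of the holomorphic $b$ with $\||Db|^2\|_{\Car}<\infty$.
\end{thm}

By contrast, not every function in $H^1(\D^2)$ is a product of two $H^2$ functions \cite{Ro}. Theorem \ref{thm:main} also gives a two-sided estimate for iterated Hilbert commutators between Sobolev spaces of mixed smoothness $1/2$ and $-1/2$; see Theorem \ref{thm:comm}.

In deducing the lower bound from a factorization, the proof resembles the approximate weak factorization method of Hyt\"onen \cite{Hy}, in the bi-parameter form developed by Airta--Hyt\"onen--Li--Martikainen--Oikari \cite{AHLMO}. There one first factors a dualizing function, starting from
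\[
h=\frac{h}{T_1^*T_2^*g}\cdot T_1^*T_2^*g,
\]
where the $T_i$ are singular integrals and $g\ge0$ is chosen so that the divisor stays away from zero on the support of $h$. Several error terms appear. They are made finite by a truncation and then absorbed all at once. We likewise write $h=(h/u)\cdot u$, where $u$ is the product logarithmic kernel applied to a positive measure $\nu$. In one parameter, division by a power of an equilibrium potential goes back to \cite{MV}. For $n=2$ we have to control
\[
\partial_1\partial_2\frac hu=\frac{\partial_1\partial_2h}{u}-\frac{\partial_1h\,\partial_2u+\partial_2h\,\partial_1u+h\,\partial_1\partial_2u}{u^2}+\frac{2h\,\partial_1u\,\partial_2u}{u^3}.
\]
The first term asks for a large $u$, but changing $u$ changes the numerators of the other terms. Moreover, we have no counterpart of the separation of supports that makes the errors small in \cite{AHLMO}. Instead, we let $\nu$ solve a nonlinear equation built from these very terms. The sum $\lambda$ of their squared truncated norms is then dominated by powers $\lambda^\theta$ with $\theta<1$, which can be absorbed. Neither capacities nor any description of the Carleson measures are used.

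The paper is arranged as follows. Section \ref{sec:prelim} contains kernel estimates and a fixed point lemma. In Section \ref{sec:dual} we study the norm dual to the Carleson condition and estimate mixed products. The factorization is proved in Section \ref{sec:fact}. Sections \ref{sec:nec} and \ref{sec:suf} give the two halves of Theorem \ref{thm:main} and complete the proof of Theorem \ref{thm:products}. Commutators are treated in Section \ref{sec:comm}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
The constants in $\lesssim$ and $\sim$ depend only on $n$, unless stated otherwise. Integrals over $\D$, $\D^n$ and $\T^n$ use normalized Lebesgue measure, and an integral without a domain is over $\D^n$. We write $\|\cdot\|_2$ for the norm of $L^2(\D^n)$, and identify a density with the measure it defines. For $0<r<1$ let
\[
X_r=\{z\colon|z_i|\le r\text{ for all }i\},
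\]
and let $L^\infty_c$ consist of the bounded Borel functions that vanish outside some $X_r$.

The letters $A,B,E,S$ denote subsets of $[n]=\{1,\dots,n\}$, and $A^c=[n]\setminus A$. The members of a partition of $[n]$ may be empty. We put
\[
R_A=\prod_{i\in A}z_i\partial_{z_i},\qquad\nabla_Bf=\sum_{A\subset B}|R_Af|.
\]
Since $D=\sum_AR_A$, we have $|Df|\le\nabla_{[n]}f$, and the Leibniz rule gives
\begin{equation}\label{eq:leibniz}
|D(fg)|\le\sum_{A\subset[n]}\nabla_Af\cdot\nabla_{A^c}g.
\end{equation}
For $G\in L^1(\D^n)$ define the holomorphic function
\[
\calC G(z)=\int\frac{G(w)\ud w}{\prod_i(1-z_i\bar w_i)}.
\]
Its Taylor coefficients are $\int G(w)\bar w^\alpha\ud w$. Hence, for $f\in\calD$ and polynomials $b$,
\begin{equation}\label{eq:repr}
f=\calC(Df),\qquad\langle\calC G,b\rangle_{\calD}=\int G\,\overline{Db}.
\end{equation}

\subsection{Positive operators and potentials}
For $z,w,\zeta\in\D$ let $\delta(z,w)=|1-z\bar w|$. This symmetric function satisfies
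\begin{equation}\label{eq:delta}
\max(|z-w|,1-|w|)\le\delta(z,w)\le2,\qquad\delta(z,w)\le\delta(z,\zeta)+|\zeta-w|,
\end{equation}
and in particular the triangle inequality. We set
\[
k(z,w)=\int_\D\frac{\ud\zeta}{\delta(z,\zeta)\delta(\zeta,w)},\qquad\omega(z,w)=\Big(\frac{\delta(z,w)}{1-|w|}\Big)^{1/4}\ge1,\qquad p=\frac{\omega}{\delta^2}.
\]

\begin{lem}\label{lem:kernels}
The kernel $p$ defines a bounded operator on $L^2(\D)$, and
\begin{align}
k(z,w)&\sim\log(4/\delta(z,w)),\label{eq:log}\\
k(w,\zeta)&\lesssim\omega(z,w)k(z,\zeta),\label{eq:growth}\\
\frac{\omega(z,w)}{\delta(z,w)}&\lesssim\int_\D\frac{p(\zeta,w)}{\delta(z,\zeta)}\ud\zeta.\label{eq:JP}
\end{align}
\end{lem}

\begin{proof}
By \cite[Proposition 1.4.10]{Ru1}, for $a>-1$ and $c>0$ we have
\[
\int_\D\frac{(1-|w|)^a}{\delta(z,w)^{2+a+c}}\ud w\le C_{a,c}(1-|z|)^{-c}.
\]
The cases $(a,c)=(-\frac34,\frac12)$ and $(-\frac12,\frac14)$ are the two conditions of Schur's test for $p$ with the function $(1-|w|)^{-1/2}$.

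Let $t=\delta(z,w)$. If $\delta(z,\zeta)\le\delta(\zeta,w)$, then $\delta(\zeta,w)\ge\max(|z-\zeta|,t/2)$. By symmetry and polar coordinates,
\[
k(z,w)\lesssim\int_0^2\frac{\ud s}{\max(s,t/2)}\lesssim\log(4/t).
\]
By \eqref{eq:delta}, both $\delta(z,\zeta)$ and $\delta(\zeta,w)$ are at most $2t+|z-\zeta|$. At least a third of every circle with centre $z$ and radius $s<1$ lies in $\D$. Therefore
\[
k(z,w)\gtrsim\int_0^1\frac{s\ud s}{(2t+s)^2}\gtrsim\log(4/t),
\]
which proves \eqref{eq:log}. For the same reasons, the region $|\zeta-z|<t/2$ contributes $\gtrsim t^2t^{-11/4}(1-|w|)^{-1/4}$ to the integral in \eqref{eq:JP}, and this is the left-hand side.

Finally, $\delta(z,\zeta)\le\delta(z,w)+\delta(w,\zeta)\le2\omega(z,w)^4\delta(w,\zeta)$. Thus
\[
\log\frac4{\delta(w,\zeta)}\le\log\frac4{\delta(z,\zeta)}+\log\big(2\omega(z,w)^4\big)\lesssim\omega(z,w)\log\frac4{\delta(z,\zeta)},
\]
and \eqref{eq:growth} follows from \eqref{eq:log}.
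\end{proof}

Let $J_A$, $K_A$ and $P_A$ be the operators that integrate a non-negative function on $\D^n$ against the kernels $1/\delta$, $k$ and $p$, respectively, in each variable $z_i$ with $i\in A$. They are the identity if $A=\emptyset$, and we omit the subscript if $A=[n]$. The operator $J_A$ is symmetric and bounded on $L^\infty$, we have $K_A=J_A^2$, and $P_A$ is bounded on $L^2$. We also apply $J$ and $K$ to finite positive measures $\nu$ with compact support in $\D^n$. We call $K\nu$ a \emph{potential}, and note that
\[
\int K\nu\ud\nu=\|J\nu\|_2^2.
\]

Potentials have holomorphic counterparts. The device of adding a large constant to the logarithm is also used in \cite{AMPS}.

\begin{lem}\label{lem:holpot}
For every potential $K\nu$ there is a holomorphic $u_\nu$ in $\D^n$ with
\[
|u_\nu|\sim K\nu,\qquad\nabla_Bu_\nu\lesssim J_{B^c}J\nu\quad\text{for all }B.
\]
In particular, $\|u_\nu\|_{\calD}\lesssim\|J\nu\|_2$.
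\end{lem}

\begin{proof}
Define
\[
\kappa(z,w)=2n+\log\frac4{1-z\bar w},\qquad u_\nu(z)=\int\prod_i\kappa(z_i,w_i)\ud\nu(w).
\]
We have $\operatorname{Re}\kappa\ge2n$ and $|\operatorname{Im}\kappa|\le\pi/2$, so the product has its argument in $[-\pi/4,\pi/4]$. As $|\kappa|\sim k$ by \eqref{eq:log}, we get $|u_\nu|\sim K\nu$. For the second claim, use $|\kappa|+|z\partial_z\kappa|\lesssim1/\delta$ in the variables of $B$ and $|\kappa|\lesssim k$ in the others.
\end{proof}

Next, a potential can be moved outside our operators.

\begin{lem}\label{lem:pull}
Let $U$ be a potential or the constant $1$, and let $\chi\ge0$. Then
\begin{equation}\label{eq:pull1}
J_A(U\chi)\lesssim U\cdot J_AP_A\chi.
\end{equation}
If $G\in L^1$ and $|G|\le U\chi$, then for all $B$
\begin{equation}\label{eq:pull2}
\nabla_B\calC G\lesssim U\cdot J_{B^c}P\chi.
\end{equation}
\end{lem}

\begin{proof}
If $w_i=z_i$ for $i\notin A$, then $U(w)\lesssim U(z)\prod_{i\in A}\omega(z_i,w_i)$ by \eqref{eq:growth}. Now \eqref{eq:JP} gives \eqref{eq:pull1}. Differentiating under the integral and using the case $A=[n]$ of the same bound for $U$, we get
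\[
\nabla_B\calC G(z)\lesssim U(z)\int\prod_{i\in B}\frac{\omega(z_i,w_i)}{\delta(z_i,w_i)^2}\prod_{i\notin B}\frac{\omega(z_i,w_i)}{\delta(z_i,w_i)}\,\chi(w)\ud w.
\]
Another application of \eqref{eq:JP} gives \eqref{eq:pull2}.
\end{proof}

\subsection{A fixed point lemma}
Let $\calM_r$ be the set of positive measures $\nu$ on $X_r$ with $\|J\nu\|_2=1$, equipped with the weak-$*$ topology. The kernel of $K$ is continuous and strictly positive on $X_r\times X_r$. Hence normalization is a homeomorphism between $\calM_r$ and the compact, convex and metrizable set of probability measures on $X_r$, and $K\nu$ is bounded below uniformly over $\nu\in\calM_r$. The kernel of each $J_AJ$ is also continuous on $X_r\times X_r$, so that
\begin{equation}\label{eq:cont}
\nu\mapsto J_AJ\nu\quad\text{is continuous from }\calM_r\text{ to }C(X_r).
\end{equation}

\begin{lem}\label{lem:fixed}
Let $\Theta\colon\calM_r\to L^\infty(X_r)$ be continuous, with $\Theta(\nu)\ge0$ and $\Theta(\nu)\ne0$ for all $\nu$. Then there is $\nu\in\calM_r$ such that
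\[
\lambda\nu=\Theta(\nu),\qquad\text{where}\quad\lambda=\int_{X_r}\Theta(\nu)K\nu\in(0,\infty).
\]
In particular, $\nu\in L^\infty_c$.
\end{lem}

\begin{proof}
By the Schauder--Tychonoff theorem \cite[Theorem 5.28]{Ru2}, a continuous self-map of a non-empty compact convex set in a locally convex space has a fixed point. Thus the continuous self-map $\nu\mapsto\Theta(\nu)/\|J\Theta(\nu)\|_2$ of $\calM_r$ has one. To identify $\lambda$, integrate $K\nu$ against both sides of $\lambda\nu=\Theta(\nu)$.
\end{proof}

\section{Carleson measures and dual characterizations}\label{sec:dual}

\subsection{Carleson measures}
For a function $\mu\ge0$ let
\[
[\mu]=\sup\Big\{\int(J\phi)^2\mu\colon\phi\ge0,\ \|\phi\|_2\le1\Big\}.
\]
The next two lemmas are standard, and we include their short proofs.

\begin{lem}\label{lem:car}
We have $\|\mu\|_{\Car}\le[\mu]\lesssim\|\mu\|_{\Car}$.
\end{lem}

\begin{proof}
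The first bound holds since $|f|\le J|Df|$ by \eqref{eq:repr}. For the second, we may assume by monotone convergence that $\mu\in L^\infty_c$. Given $\phi\ge0$ with $\|\phi\|_2\le1$, let $\nu=\mu J\phi\in L^\infty_c$ and $I=\int(J\phi)^2\mu<\infty$. Then $I=\int\phi\,J\nu\le\|J\nu\|_2$, while Lemma \ref{lem:holpot} gives
\[
\|J\nu\|_2^2=\int K\nu\cdot J\phi\cdot\mu\lesssim\Big(\int|u_\nu|^2\mu\Big)^{1/2}I^{1/2}\lesssim\|\mu\|_{\Car}^{1/2}\|J\nu\|_2\,I^{1/2}.
\]
Hence $I\lesssim\|\mu\|_{\Car}$.
\end{proof}

\begin{lem}\label{lem:schur}
Let $\sigma\ge0$ be bounded and $\phi\ge0$. With the convention $0/0=0$, we have
\[
\int(J_A\phi)^2\frac{\sigma}{K_A\sigma}\le\|\phi\|_2^2.
\]
In particular, $[\sigma/K\sigma]\le1$.
\end{lem}

\begin{proof}
This is trivial for $A=\emptyset$. Otherwise fix the variables outside $A$. A slice on which $\sigma=0$ almost everywhere contributes nothing. On any other slice $J_A\sigma>0$, and the Cauchy--Schwarz inequality gives
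\[
(J_A\phi)^2\le J_A(\phi^2/J_A\sigma)\cdot K_A\sigma.
\]
Multiply by $\sigma/K_A\sigma$, integrate, and use the symmetry of $J_A$.
\end{proof}

\subsection{The dual norm}
For a measurable $G$ we define
\[
\|G\|_*=\sup\Big\{\int|G|\sqrt\mu\colon[\mu]\le1\Big\}.
\]
This quantity is countably subadditive and respects monotone limits. By homogeneity,
\begin{equation}\label{eq:holder}
\int|G\beta|\le\|G\|_*\,[|\beta|^2]^{1/2}.
\end{equation}
It can be computed with a single potential. Related descriptions of duals of classes of trace measures are found in Kalton--Verbitsky \cite{KV}.

\begin{prop}\label{prop:dual}
For every $G\in L^\infty_c$ there is $0\le\nu\in L^\infty_c$ with $\|J\nu\|_2=1$ and
\[
\|G\|_*=\Big\|\frac{G}{K\nu}\Big\|_2=\int|G|\Big(\frac{\nu}{K\nu}\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
We may assume that $G\ne0$. Choose $r$ so that $G$ vanishes outside $X_r$, and apply Lemma \ref{lem:fixed} to $\Theta(\nu)=|G|^2/(K\nu)^3$. With $U=K\nu$ we obtain $\lambda\nu=|G|^2/U^3$ and $\lambda=\|G/U\|_2^2$. Therefore
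\[
\int|G|(\nu/U)^{1/2}=\lambda^{-1/2}\int|G|^2/U^2=\|G/U\|_2.
\]
The left-hand side is at most $\|G\|_*$ by Lemma \ref{lem:schur}. Conversely, if $[\mu]\le1$, then $\int U^2\mu\le1$ because $U=J(J\nu)$. Thus $\int|G|\sqrt\mu\le\|G/U\|_2$.
\end{proof}

\subsection{Mixed products}
The following estimate handles the mixed terms of the Leibniz rule.

\begin{prop}\label{prop:bilinear}
For all $A\subset[n]$ and non-negative $\phi,\psi\in L^2$ we have
\[
\|J_A\phi\cdot J_{A^c}\psi\|_*\le\|\phi\|_2\|\psi\|_2.
\]
\end{prop}

\begin{proof}
By monotone convergence we may take $\phi,\psi\in L^\infty_c$. Each variable is left unintegrated in one of the two factors, so $G=J_A\phi\cdot J_{A^c}\psi\in L^\infty_c$. Let $\nu$ be given by Proposition \ref{prop:dual} and set $\sigma=K_A\nu$. Then $\sigma$ is bounded, and almost everywhere
\[
\frac{\nu}{K\nu}=\frac{\nu}{K_A\nu}\cdot\frac{\sigma}{K_{A^c}\sigma}.
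\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:schur},
\[
\|G\|_*\le\Big(\int(J_A\phi)^2\frac{\nu}{K_A\nu}\Big)^{1/2}\Big(\int(J_{A^c}\psi)^2\frac{\sigma}{K_{A^c}\sigma}\Big)^{1/2}\le\|\phi\|_2\|\psi\|_2.\qedhere
\]
\end{proof}

The derivatives of a quotient contain longer products, so we need a version with more factors.

\begin{prop}\label{prop:multi}
Let $l\ge0$ and let $B_0,\dots,B_l$ be a partition of $[n]$. If $\phi_j\ge0$, $\|\phi_j\|_2\le1$ and $[\mu]\le1$, then
\[
\int\Big(\prod_{j=0}^lJ_{B_j^c}\phi_j\Big)^{2/(l+1)}\mu^{l/(l+1)}\le C_{n,l}.
\]
\end{prop}

\begin{proof}
For $l=0$ the integral is $\|\phi_0\|_2^2$. Let $l\ge1$ and assume the claim for $l-1$. By monotone convergence we may take $\phi_0,\phi_1\in L^\infty_c$. We will merge the first two factors.

The triangle inequality for $\delta$ can be written as
\[
\frac1{\delta(z,w)\delta(z,w')}\le\frac1{\delta(z,w)\delta(w,w')}+\frac1{\delta(z,w')\delta(w',w)},
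\]
a form familiar from the theory of quasi-metric kernels \cite{KV}. Multiplying these inequalities over the variables of a set $E$, we find for $\phi,\psi\ge0$ that
\[
J_E\phi\cdot J_E\psi\le\sum_{E'\subset E}J_E\big(J_{E'}\phi\cdot J_{E\setminus E'}\psi\big).
\]
We take $E=(B_0\cup B_1)^c$, $\phi=J_{B_1}\phi_0$ and $\psi=J_{B_0}\phi_1$. The sets $B_1\cup E'$ and $B_0\cup(E\setminus E')$ are complementary, and so
\[
J_{B_0^c}\phi_0\cdot J_{B_1^c}\phi_1\le J_EG,\qquad G:=\sum_{A\subset[n]}J_A\phi_0\cdot J_{A^c}\phi_1\in L^\infty_c.
\]
Propositions \ref{prop:dual} and \ref{prop:bilinear} provide $U=K\nu$ with $\|J\nu\|_2=1$ and $\|G/U\|_2\le2^n$. By \eqref{eq:pull1} we have $J_EG\lesssim U\cdot J_E\chi$, where $\chi=P_E(G/U)$ satisfies $\|\chi\|_2\lesssim1$.

Thus the product in the statement is $\lesssim UF$, where $F=J_E\chi\prod_{j=2}^lJ_{B_j^c}\phi_j$. H\"older's inequality gives
\[
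\int(UF)^{2/(l+1)}\mu^{l/(l+1)}\le\Big(\int U^2\mu\Big)^{1/(l+1)}\Big(\int F^{2/l}\mu^{(l-1)/l}\Big)^{l/(l+1)}.
\]
The first integral on the right is at most $1$. The second is controlled by the induction hypothesis for the partition $B_0\cup B_1,B_2,\dots,B_l$.
\end{proof}

\section{Factorization and corollaries}\label{sec:fact}

We will estimate the quotient only on $X_r$, since the absorption needs a quantity that is known to be finite. The truncation is removed with the next lemma.

\begin{lem}\label{lem:limit}
Let $r_m\to1$, and let $u_m,v_m$ be holomorphic in $\D^n$ with $\|u_m\|_{\calD}\le M_1$ and $\|Dv_m\|_{L^2(X_{r_m})}\le M_2$. Then there are $u,v$ with $\|u\|_{\calD}\le M_1$ and $\|v\|_{\calD}\le M_2$ such that, along a subsequence, the Taylor coefficients of $u_mv_m$ and $u_mDv_m$ converge to those of $uv$ and $u\,Dv$.
\end{lem}

\begin{proof}
We have
\[
\|Dv_m\|_{L^2(X_{r_m})}^2=\sum_\alpha(\alpha_1+1)\cdots(\alpha_n+1)r_m^{2|\alpha|+2n}|\hat v_m(\alpha)|^2.
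\]
By a diagonal argument, all coefficients of $u_m$ and $v_m$ converge along a subsequence. Fatou's lemma gives the norm bounds for the limits. Each coefficient of a product involves only finitely many coefficients of the factors.
\end{proof}

\begin{thm}\label{thm:fact}
For every $G\in L^\infty_c$ there are $u,v\in\calD$ with
\[
\calC G=uv,\qquad\|u\|_{\calD}\lesssim1,\qquad\|v\|_{\calD}\lesssim\|G\|_*.
\]
\end{thm}

\begin{proof}
Write $h=\calC G$. We may assume that $h\not\equiv0$ and $\|G\|_*=1$. Let $\nu_0$ be given by Proposition \ref{prop:dual}, and put $\phi=J\nu_0$ and $\psi=P(|G|/K\nu_0)$. Then $\|\phi\|_2=1$, $\|\psi\|_2\lesssim1$, and \eqref{eq:pull2} says that
\begin{equation}\label{eq:hbound}
\nabla_Bh\lesssim J\phi\cdot J_{B^c}\psi\qquad\text{for all }B.
\end{equation}

We first list the terms produced by a division. Fix $r\in(0,1)$. Let $\pi=(B_0,\dots,B_l)$ run over the finitely many ordered partitions of $[n]$ with $0\le l=l(\pi)\le n$. For $\nu\in\calM_r$ set
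\[
F_\pi(\nu)=\nabla_{B_0}h\cdot\prod_{j=1}^lJ_{B_j^c}J\nu.
\]
The function $u_\nu$ of Lemma \ref{lem:holpot} has no zeros. By the quotient rule, $R_A(h/u_\nu)$ is the sum of the terms
\[
(-1)^l\,u_\nu^{-l-1}\,R_{A_0}h\prod_{j=1}^lR_{A_j}u_\nu
\]
over the ordered partitions $(A_0,\dots,A_l)$ of $A$ in which $A_1,\dots,A_l$ are non-empty. Taking $B_0=A_0\cup A^c$ and $B_j=A_j$ for $j\ge1$, we deduce from Lemma \ref{lem:holpot} that
\begin{equation}\label{eq:quotient}
|D(h/u_\nu)|\lesssim\sum_\pi\frac{F_\pi(\nu)}{(K\nu)^{l+1}}.
\end{equation}

We now choose $\nu$. On $X_r$ define
\[
\Theta(\nu)=\sum_\pi\frac{F_\pi(\nu)^2}{(K\nu)^{2l+3}}.
\]
This map is continuous from $\calM_r$ to $C(X_r)$ by \eqref{eq:cont}. Its values are non-zero, as $F_\pi(\nu)\ge|h|$ for the partition with $l=0$. Let $\nu$ and $\lambda$ be given by Lemma \ref{lem:fixed}, and abbreviate $U=K\nu$ and $F_\pi=F_\pi(\nu)$. Then
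\begin{equation}\label{eq:lambda}
\lambda=\sum_\pi\int_{X_r}\frac{F_\pi^2}{U^{2l+2}}<\infty.
\end{equation}
The function $\mu=\nu/U$ satisfies $[\mu]\le1$ by Lemma \ref{lem:schur}. The equation $\lambda\nu=\Theta(\nu)$ shows that $F_\pi^2/U^{2l+4}\le\lambda\mu$ on $X_r$ for every $\pi$. Hence, on $X_r$,
\begin{equation}\label{eq:pointwise}
\frac{F_\pi^2}{U^{2l+2}}=F_\pi^{2/(l+2)}\Big(\frac{F_\pi^2}{U^{2l+4}}\Big)^{(l+1)/(l+2)}\le F_\pi^{2/(l+2)}(\lambda\mu)^{(l+1)/(l+2)}.
\end{equation}

It remains to absorb. By \eqref{eq:hbound},
\[
F_\pi\lesssim J\phi\cdot J_{B_0^c}\psi\cdot\prod_{j=1}^lJ_{B_j^c}(J\nu).
\]
This is a product of $l+2$ factors as in Proposition \ref{prop:multi}, for the partition $\emptyset,B_0,\dots,B_l$, and the functions $\phi,\psi,J\nu$ have $L^2$ norms $\lesssim1$. Integrating \eqref{eq:pointwise} and summing over $\pi$, we obtain
\[
\lambda\lesssim\sum_{l=0}^n\lambda^{(l+1)/(l+2)}.
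\]
All exponents are less than $1$ and $\lambda$ is finite. Therefore $\lambda\lesssim1$, uniformly in $r$.

For every $r$ we have thus found a factorization $h=u_\nu\cdot(h/u_\nu)$ with $\|u_\nu\|_{\calD}\lesssim1$ and, by \eqref{eq:quotient} and \eqref{eq:lambda}, $\|D(h/u_\nu)\|_{L^2(X_r)}\lesssim1$. Lemma \ref{lem:limit} completes the proof.
\end{proof}

\begin{cor}\label{cor:fact}
For every holomorphic $h$, the quantities \textup{(2)} and \textup{(3)} of Theorem \ref{thm:products} are $\lesssim\|Dh\|_*$.
\end{cor}

\begin{proof}
Suppose that $\|Dh\|_*<\infty$ and let $G_r=1_{X_r}Dh$, so that $\|G_r\|_*\le\|Dh\|_*$. The Taylor coefficients of $\calC G_r$ are $r^{2|\alpha|+2n}\hat h(\alpha)$, and they converge to those of $h$ as $r\to1$. The bound for (2) follows from Theorem \ref{thm:fact} and Lemma \ref{lem:limit}.

For (3), apply Proposition \ref{prop:dual} to $G_r$ and let $u_r$ be the corresponding function of Lemma \ref{lem:holpot}. As $D$ is a bijection on holomorphic functions, we can define $v_r$ by $Dh=u_rDv_r$. Then $\|u_r\|_{\calD}\lesssim1$ and $\|Dv_r\|_{L^2(X_r)}\lesssim\|Dh\|_*$, and Lemma \ref{lem:limit} applies again.
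\end{proof}

\section{Necessary conditions for the boundedness of Hankel forms}\label{sec:nec}

With the factorization available, the lower bound only requires choosing the dualizing function.

\begin{prop}\label{prop:nec}
For every holomorphic $b$ we have $\||Db|^2\|_{\Car}^{1/2}\lesssim\|H_b\|$.
\end{prop}

\begin{proof}
Assume first that $b$ is a polynomial. Then $|\langle uv,b\rangle_{\calD}|\le\|H_b\|\|u\|_{\calD}\|v\|_{\calD}$ for all $u,v\in\calD$, since $u$ and $v$ may be replaced by Taylor polynomials of high order. Let $\|f\|_{\calD}\le1$ and $r<1$, and set
\[
G=1_{X_r}|f|^2Db,\qquad I=\int_{X_r}|f|^2|Db|^2<\infty.
\]
The Cauchy--Schwarz inequality and Lemma \ref{lem:car} give $\|G\|_*\le I^{1/2}$. By \eqref{eq:repr} and Theorem \ref{thm:fact},
\[
I=\langle\calC G,b\rangle_{\calD}=\langle uv,b\rangle_{\calD}\lesssim\|H_b\|\,I^{1/2}.
\]
Thus $I\lesssim\|H_b\|^2$, and we let $r\to1$.

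For a general $b$, let $b_m$ be its Fej\'er means on the torus. These polynomials are averages of rotations of $b$, so that $\|H_{b_m}\|\le\|H_b\|$. Moreover, $Db_m\to Db$ pointwise in $\D^n$. The claim follows from Fatou's lemma.
\end{proof}

\section{Sufficient conditions for the boundedness of Hankel forms}\label{sec:suf}

The next estimate matches Proposition \ref{prop:nec}, and together they prove Theorem \ref{thm:main}.

\begin{prop}\label{prop:suf}
For $f,g\in\calD$ we have
\begin{equation}\label{eq:Dfg}
\|D(fg)\|_*\lesssim\|f\|_{\calD}\|g\|_{\calD}.
\end{equation}
Consequently, $\|H_b\|\lesssim\||Db|^2\|_{\Car}^{1/2}$ for every holomorphic $b$.
\end{prop}

\begin{proof}
By \eqref{eq:repr} and \eqref{eq:pull2} with $U=1$,
\begin{equation}\label{eq:fbound}
\nabla_Bf\lesssim J_{B^c}P|Df|,\qquad\big\|P|Df|\big\|_2\lesssim\|f\|_{\calD},
\end{equation}
and likewise for $g$. Now \eqref{eq:Dfg} follows from \eqref{eq:leibniz} and Proposition \ref{prop:bilinear}. If $\||Db|^2\|_{\Car}<\infty$, then $Db\in L^2$, and $\langle fg,b\rangle_{\calD}=\int D(fg)\overline{Db}$ for polynomials $f,g$. We conclude by \eqref{eq:holder} and Lemma \ref{lem:car}.
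\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
A series $\sum_jf_jg_j$ with $\sum_j\|f_j\|_{\calD}\|g_j\|_{\calD}<\infty$ converges locally uniformly and can be differentiated term by term. Hence \eqref{eq:Dfg} and Corollary \ref{cor:fact} give
\[
\|Dh\|_*\lesssim(1)\le(2)\lesssim\|Dh\|_*.
\]
Next, $\|u\,Dv\|_*\le\|u\|_{\calD}\|v\|_{\calD}$ by the Cauchy--Schwarz inequality and Lemma \ref{lem:car}. Thus $\|Dh\|_*\le(3)\lesssim\|Dh\|_*$ as well.

If $\||Db|^2\|_{\Car}<\infty$, then \eqref{eq:holder} and Lemma \ref{lem:car} show that $h\mapsto\int Dh\,\overline{Db}$ is bounded on $\calD\odot\calD$. Conversely, since $h=h\cdot1$, a bounded functional on $\calD\odot\calD$ is given on $\calD$ by some $b\in\calD$, and $\|H_b\|$ is at most its norm. Proposition \ref{prop:nec} applies to $b$. The two functionals agree on the polynomials, which are dense in $\calD\odot\calD$.
\end{proof}

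\section{Sobolev estimates for iterated commutators}\label{sec:comm}

We finish with two consequences on the torus. Let $W$ be the Sobolev space of mixed smoothness $1/2$ on $\T^n$, normed by
\[
\|f\|_W^2=\sum_{\alpha\in\mathbb Z^n}(1+|\alpha_1|)\cdots(1+|\alpha_n|)|\hat f(\alpha)|^2.
\]
For an operator $T$ from trigonometric polynomials to distributions, $\|T\|_{W\to W^*}$ is the supremum of $|\int_{\T^n}Tf\cdot\bar g|$ over trigonometric polynomials $f,g$ in the unit ball of $W$. Here the integral denotes the distributional pairing. We identify a distribution $V$ with the operator of multiplication by $V$, and write $\wt V$ for its Poisson extension to $\D^n$.

Let $\tau_S$ conjugate the variables $z_i$ with $i\in S$. Composition with $\tau_S$ commutes with every $J_A$, and it preserves $[\,\cdot\,]$ and the norm of $W$.

\subsection{A Nehari theorem}
By Theorem \ref{thm:main} and the next proposition with $\beta=Db$, every bounded Hankel form on $\calD$ is the restriction of a bounded multiplication form on $W$.

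\begin{prop}\label{prop:nehari}
Let $\beta\in L^2(\D^n)$ be holomorphic, and identify it on $\T^n$ with its boundary distribution. For all trigonometric polynomials $f,g$ we have
\[
\Big|\int_{\T^n}fg\bar\beta\Big|\lesssim[|\beta|^2]^{1/2}\|f\|_W\|g\|_W.
\]
\end{prop}

\begin{proof}
A computation with monomials shows that $\int_{\T^n}F\bar\beta=\int DF\,\bar\beta$ for every polynomial $F$ in $z$ and $\bar z$. We take $F=\wt f\,\wt g$. Splitting the frequencies into orthants, we write $\wt f=\sum_Sf_S\circ\tau_S$, where the $f_S$ are holomorphic and $\sum_S\|f_S\|_{\calD}^2=\|f\|_W^2$. The operator $z_i\partial_{z_i}$ annihilates $f_S\circ\tau_S$ if $i\in S$, and commutes with composition by $\tau_S$ otherwise. By \eqref{eq:fbound}, we therefore have $\nabla_B\wt f\lesssim J_{B^c}\phi$ for all $B$, where
\[
\phi=\sum_S(P|Df_S|)\circ\tau_S,\qquad\|\phi\|_2\lesssim\|f\|_W.
\]
The same holds for $g$. Hence $\|DF\|_*\lesssim\|f\|_W\|g\|_W$ by \eqref{eq:leibniz} and Proposition \ref{prop:bilinear}, and \eqref{eq:holder} finishes the proof.
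\end{proof}

\subsection{Iterated commutators}
Let $\Pi_i$ be the projection onto the frequencies $\alpha_i\ge0$. Up to a unimodular factor and the convention at frequency zero, $2\Pi_i-1$ is the Hilbert transform in the $i$th variable. The commutator
\[
\Gamma_V=[\Pi_1,[\Pi_2,\dots[\Pi_n,V]\dots]]
\]
has the matrix
\begin{equation}\label{eq:matrix}
\int_{\T^n}\Gamma_Vz^\gamma\cdot\overline{z^\alpha}=\hat V(\alpha-\gamma)\prod_{i=1}^n\big(1_{\alpha_i\ge0}-1_{\gamma_i\ge0}\big).
\end{equation}
It does not depend on the coefficients $\hat V(\eta)$ with $\eta_1\cdots\eta_n=0$, so we normalize these to vanish.

\begin{thm}\label{thm:comm}
Let $V$ be a distribution on $\T^n$ with $\hat V(\eta)=0$ whenever $\eta_1\cdots\eta_n=0$. Then
\[
\|\Gamma_V\|_{W\to W^*}\sim\|V\|_{W\to W^*}\sim\big\||\wt V|^2\big\|_{\Car}^{1/2}.
\]
\end{thm}

\begin{proof}
Write $\wt V=\sum_S\beta_S\circ\tau_S$, where each $\beta_S$ is holomorphic and divisible by $e(z)=z_1\cdots z_n$. We compare the three quantities with $M=\max_S[|\beta_S|^2]^{1/2}$, using Lemma \ref{lem:car} freely. The projections are contractions on $W$, so Proposition \ref{prop:nehari} gives
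\[
\|\Gamma_V\|_{W\to W^*}\le2^n\|V\|_{W\to W^*}\lesssim M.
\]
The triangle inequality gives $[|\wt V|^2]^{1/2}\le2^nM$.

For the converse bounds it suffices to estimate $\beta_\emptyset$. Indeed, replacing $V$ by $V\circ\tau_S$ puts $\beta_S$ in the place of $\beta_\emptyset$ and preserves $[|\wt V|^2]$. It changes $\|\Gamma_V\|_{W\to W^*}$ by at most a bounded factor, as one sees by substituting $-1-\alpha_i$ and $-1-\gamma_i$ for $\alpha_i$ and $\gamma_i$, $i\in S$, in \eqref{eq:matrix}.

Let $f,g$ be holomorphic polynomials. If $Db=\beta_\emptyset/e$, then \eqref{eq:matrix} shows that
\[
\int_{\T^n}\Gamma_V(\overline{ef})\,\bar g=\int_{\T^n}V\,\overline{efg}=\overline{\langle fg,b\rangle_{\calD}}.
\]
Thus $\|H_b\|\lesssim\|\Gamma_V\|_{W\to W^*}$. As $|\beta_\emptyset|\le|Db|$, Proposition \ref{prop:nec} yields $[|\beta_\emptyset|^2]^{1/2}\lesssim\|\Gamma_V\|_{W\to W^*}$.

Finally, suppose that $[|\wt V|^2]<\infty$, so that $\wt V\in L^2(\D^n)$, and now let $Db=\beta_\emptyset$. By orthogonality, $\langle fg,b\rangle_{\calD}=\int D(fg)\overline{\wt V}$. Hence $\|H_b\|\lesssim[|\wt V|^2]^{1/2}$ by \eqref{eq:holder} and \eqref{eq:Dfg}, and Proposition \ref{prop:nec} gives $[|\beta_\emptyset|^2]\lesssim[|\wt V|^2]$.
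\end{proof}

\end{document}
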